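\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\g}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{section}

\title{There are infinitely many primitive weird numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every large $k$ there are $\gg 2^k/k$ primitive weird
numbers of the form $2^kpq$, which answers a question of Benkoski and
Erd\H os. The main step is a mean square estimate for primes in intervals
of length $x^{1/3+\eps}$, valid inside every interval of length slightly
less than $x^{2/3}$.
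\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma(n)$ be the sum of the divisors of $n$. A positive integer $n$
is \emph{weird} if $\sigma(n)>2n$ and yet $n$ is not a sum of distinct
proper divisors of itself. The first examples are $70$, $836$ and $4030$.
In 1974, Benkoski and Erd\H os \cite{BE} showed that the weird numbers have
positive density. One weird number produces many others, since $np$ is weird
whenever $n$ is weird and $p>\sigma(n)$ is prime. A weird number is
therefore called \emph{primitive} if none of its proper divisors is weird.
Benkoski and Erd\H os \cite[p.~621]{BE} asked whether there are infinitely
many primitive weird numbers. This question and the existence of an odd
weird number make up Problem 470 in Bloom's list \cite{Bl}.

Large examples have been found by Kravitz \cite{Kr}, by Iannucci \cite{Ia},
and by Amato, Hasler, Melfi and Parton \cite{AHMP1}, \cite{AHMP2}. Most of
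the known ones have the form $2^kpq$ with $p$ and $q$ prime. The strongest
previous result on the question is due to Melfi \cite{Me}. He conjectured
that there are infinitely many primitive weird numbers of this form, and
proved it on the hypothesis that consecutive primes satisfy
\be\label{melfi}
p_{n+1}-p_n<\tfrac1{10}\,p_n^{1/2}
\ee
for all large $n$. The inequality \eqref{melfi} is not known to follow from
the Riemann hypothesis. Unconditionally, the exponent $1/2$ must be replaced
by $0.525$ \cite{BHP}, or by $0.52$ \cite{Li1}.

Our first theorem answers the question of Benkoski and Erd\H os and proves
Melfi's conjecture.

\begin{theorem}\label{Theorem1}
There is a constant $c>0$ such that, for every sufficiently large integer
$k$, there are at least $c\,2^k/k$ pairs of primes $2^{k+1}<p<q<2^{k+3}$ for
which $2^kpq$ is a primitive weird number.
\end{theorem}

Melfi takes $p$ and $q$ at distance $O(\sqrt x)$ from $x=2^{k+2}$. We take
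them at a much larger distance $U$. Once $p$ is chosen, $q$ has to lie in
a prescribed interval of length $H$, where $HU$ is a small multiple of $x$.
We thus need primes in most of the intervals of length $H$ inside one given
window of length $U$.

Almost all intervals near $x$ are known to contain primes even when $H$ is a
small power of $x$ (see e.g. \cite{Li2}), but the exceptional sets in such
theorems are large enough to cover our window. The same is true under the
Riemann hypothesis. With $\psi$ denoting Chebyshev's function, the
conditional estimate of Selberg \cite{Se} (see also \cite{SV}) is
$$
\int_x^{2x}\bigl(\psi(y+H)-\psi(y)-H\bigr)^2\,dy\ll xH\log^2x,
$$
and this gives information about a window of length $U$ only if $HU$
exceeds $x\log^2x$. Our second theorem is unconditional, and it allows $HU$
to be smaller than $x$ by a power of $x$.

\begin{theorem}\label{Theorem2}
There is an absolute constant $C\ge1$ with the following property. Fix
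$0<\del\le\frac1{100}$ and $\eps>0$. If $x$ is sufficiently large in terms
of $\del$ and $\eps$, and
$$
x^{1/3+\eps}\le H\le x^{1/2},\qquad x^{2/3-\del}\le U\le x^{2/3},
$$
then
$$
\int_x^{x+U}\bigl(\psi(y+H)-\psi(y)-H\bigr)^2\,dy\le C\del\,UH^2 .
$$
\end{theorem}

{\bf Remarks.} By duality, Theorem \ref{Theorem2} reduces to estimating
$\sum_p\g(p)$ for a function $\g$ which is supported near the window and
varies slowly. The main new ingredient is Lemma \ref{TypeII}. It shows that
a bilinear sum $\sum\alpha_m\beta_n\g(mn)$ is small unless $\g$ correlates
with a quadratic phase. For the function $\g$ that we need, such
correlations are excluded by a theorem of Matom\"aki, Shao, Tao and
Ter\"av\"ainen \cite{MSTT}, stated below as Theorem MSTT. Because of this
input, the meaning of ``sufficiently large'' in both theorems is
ineffective.

Several ideas come from earlier work. Green and Sawhney \cite{GS}
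controlled bilinear sums by uniformity norms in a different problem about
primes. The local linearization of a hyperbola, with its threshold
$x^{1/3}$, is classical and also plays a role in \cite{MSTT}. The second half
of Lemma \ref{quadratic} is the duality argument familiar from Strichartz
estimates \cite{St}, and Lemma \ref{primes} is a simple case of Harman's
sieve \cite{Ha}. The way we verify that $2^kpq$ is weird follows \cite{Me}
and \cite[Theorem 3.1]{AHMP1}. Our method does not decide whether odd weird
numbers exist.

\bigskip

{\bf Corollary.} For large $X$, the number of primitive weird numbers up to
$X$ is
$$
\gg \frac{X^{1/3}}{\log X}.
$$
To see this, apply Theorem \ref{Theorem1} with the largest $k$ for which
$2^{3k+6}\le X$.

%
\section{Preliminaries for Theorem \ref{Theorem2}}
%

We write $e(t)=e^{2\pi it}$ and $\widehat F(\xi)=\int F(y)e(-\xi y)\,dy$,
and $\|t\|$ is the distance from $t$ to the nearest integer. The letter $p$
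denotes a prime, $P^-(n)$ is the least prime factor of $n$, and $\Pi(z)$ is
the product of the primes less than $z$. A set of real numbers is
\emph{$\rho$-spaced} if any two of its elements differ by at least $\rho$.

We use the large sieve in the following form, which is dual to the mean
value theorem of Montgomery and Vaughan \cite{MV}. If $F$ is supported in an
interval of length $L$ and the numbers $\xi_i$ are $\rho$-spaced, then
\be\label{LS}
\sum_i|\widehat F(\xi_i)|^2\ll(L+\rho^{-1})\int|F(y)|^2\,dy .
\ee

\begin{lemma}\label{quadratic}
Let $g$ be a smooth real function supported in $[-2,2]$, with $|g|\le1$.
For real $\tau$ put
$$
g_\tau(y)=g(y)e(\tau y^2),\qquad
G(\tau)=\int|\widehat{g_\tau}(\eta)|^4\,d\eta,
$$
and suppose that $|\widehat{g_\tau}(\eta)|\le\kappa$ for all real $\tau$ and
$\eta$. Then, for every finite $\rho$-spaced set $\TT$,
\begin{align}
\sum_{\tau\in\TT}G(\tau)&\ll(1+\rho^{-1})\log(2+|\TT|),\label{G1}\\
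\sum_{\tau\in\TT}G(\tau)&\ll\kappa^2+(|\TT|/\rho)^{1/2}.\label{G2}
\end{align}
The implied constants are absolute.
\end{lemma}

\begin{proof}
By Plancherel's theorem,
$$
G(\tau)=\|g_\tau*g_\tau\|_2^2
=8\int_{-2}^2\Bigl|\int_0^2g(s+r)g(s-r)e(2\tau r^2)\,dr\Bigr|^2ds .
$$
Let $r_0=(2+|\TT|)^{-1/2}$. The range $r\le r_0$ contributes
$O(r_0^2|\TT|)=O(1)$ to the sum over $\tau$. In the range $r>r_0$ we put
$z=2r^2$. The inner integral becomes
$\int_{2r_0^2}^8b_s(z)e(\tau z)\,dz$, where $b_s(z)\ll z^{-1/2}$ and $b_s$
does not depend on $\tau$. Since $\int|b_s|^2\ll\log(2+|\TT|)$, the bound
\eqref{G1} follows from \eqref{LS}.

For \eqref{G2}, denote the sum by $\Sigma$ and define $\varphi_\tau$ by
$\widehat{\varphi_\tau}=|\widehat{g_\tau}|^2\,\widehat{g_\tau}$. This is a
Schwartz function, and
\be\label{phitau}
\|\varphi_\tau\|_2^2=\int|\widehat{g_\tau}|^6\le\kappa^2G(\tau),\qquad
\|\widehat{\varphi_\tau}\|_1=\int|\widehat{g_\tau}|^3\le2G(\tau)^{1/2}.
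\ee
By Plancherel's theorem again,
$G(\tau)=\int g(y)e(\tau y^2)\overline{\varphi_\tau(y)}\,dy$. Summing over
$\tau$ and using Cauchy's inequality, we get
$$
\Sigma^2\le4\sum_{\tau,\tau'\in\TT}\int\varphi_\tau(y)
\overline{\varphi_{\tau'}(y)}\,e((\tau'-\tau)y^2)\,dy .
$$
By \eqref{phitau}, the terms with $\tau=\tau'$ total
$O(\kappa^2\Sigma)$. For $\lam\ne0$, the Fourier transform of
$e(\lam y^2)$ has constant modulus $|2\lam|^{-1/2}$. Hence a term with
$\tau\ne\tau'$ is
$$
\ll|\tau-\tau'|^{-1/2}\|\widehat{\varphi_\tau}\|_1
\|\widehat{\varphi_{\tau'}}\|_1
\ll|\tau-\tau'|^{-1/2}\bigl(G(\tau)+G(\tau')\bigr).
$$
For each $\tau$ we have
$\sum_{\tau'\ne\tau}|\tau-\tau'|^{-1/2}\ll(|\TT|/\rho)^{1/2}$. Therefore
$\Sigma^2\ll(\kappa^2+(|\TT|/\rho)^{1/2})\Sigma$, which gives \eqref{G2}.
\end{proof}

For the rest of this section, fix $0<\eps\le\del\le\frac1{100}$, let $x$ be
large, and let
\be\label{params}
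x^{2/3-\del}\le U\le x^{2/3},\qquad H_0=x^{1/3+\eps},\qquad
D=x^{1/3+2\del},\qquad \LL=\log x .
\ee
Let $\g$ be a smooth real function supported in $[x-2U,x+2U]$, with
\be\label{gamma}
|\g|\le1,\qquad \g^{(j)}\ll_jH_0^{-j}\quad(j\ge1),
\ee
and put
\be\label{kappa}
\kappa=\frac1U\sup_P\Bigl|\int\g(a)e(P(a))\,da\Bigr|,
\ee
where $P$ runs over real polynomials of degree at most $2$. Note that
$\kappa\le4$. Implied constants may depend on $\del$, $\eps$ and the
constants in \eqref{gamma}, unless they are said to be absolute.

\begin{lemma}\label{lattice}
Let $x^{1/3}\le K\le2x^{1/2}$ and $Y=H_0K/U$. Let $\Phi(a,t)$ be a smooth
function supported in $|a-x|\le2U$, $K/2\le t\le3K$, with
$$
\partial_a^i\partial_t^j\Phi\ll H_0^{-i}Y^{-j}\qquad
(0\le i\le2,\ 0\le j\le1).
$$
Then
$$
\sum_{m,n\in\ZZ}\Phi(mn,m)=\iint\Phi(a,t)\,da\,\frac{dt}t+O(Ux^{-\eps}).
$$
\end{lemma}

\begin{proof}
By \eqref{params}, $x^\eps\le Y\le K/10$. We first show that if $f$ is
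supported in $[K/2,3K]$ with $f\ll1$ and $f'\ll1/Y$, then for $|a-x|\le2U$
and integers $\ell\ne0$,
\be\label{vdc}
\sum_mf(m)e(\ell a/m)\ll\Bigl(\frac KY+\Bigl(\frac{|\ell|x}K\Bigr)^{1/2}
\Bigr)\LL .
\ee
Put $\theta(t)=\ell a/t$ and $\lam=|\ell|x/K^3$, so that
$|\theta''(t)|\asymp\lam$ for $t\asymp K$. If $\lam\ge1$ then \eqref{vdc} is
trivial. Otherwise let $Z=\lceil\min(Y,\lam^{-1/2})\rceil$. The sum equals
$$
\frac1Z\sum_{K/4\le m\le3K}\ \sum_{i=1}^Zf(m+i)e(\theta(m+i)).
$$
As a function of $i\in[0,Z]$, the quantity
$f(m+i)e(\theta(m+i)-i\theta'(m))$ is bounded and has bounded variation. By
partial summation, the inner sum is $\ll\min(Z,\|\theta'(m)\|^{-1})$. The
numbers $\theta'(m)$ are monotonic, with successive differences of size
$\asymp\lam$. Since $\lam K\ge1/4$, they lie in $O(\lam K)$ unit intervals,
and each of these intervals contributes $O(Z+\lam^{-1}\LL)=O(\lam^{-1}\LL)$.
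The sum is thus $O(K\LL/Z)$, which proves \eqref{vdc}.

Poisson summation in $n$ gives
$$
\sum_{m,n}\Phi(mn,m)=\sum_{\ell\in\ZZ}\int\sum_m\frac{\Phi(a,m)}m\,
e(\ell a/m)\,da .
$$
When $\ell=0$, we replace the sum over $m$ by an integral and obtain the
main term, with error $O(U/Y)=O(Ux^{-\eps})$. When $0<|\ell|\le K/H_0$, we
apply \eqref{vdc} with $f(t)=K\Phi(a,t)/t$. When $|\ell|>K/H_0$, we
integrate by parts twice in $a$ and apply \eqref{vdc} with
$f(t)=H_0^2\,t\,\partial_a^2\Phi(a,t)/K$. As $K/Y=U/H_0$, the terms with
$\ell\ne0$ total
\begin{align*}
&\ll\frac{U\LL}K\sum_{\ell\ge1}\min\Bigl(1,\frac{K^2}{H_0^2\ell^2}\Bigr)
\Bigl(\frac U{H_0}+\Bigl(\frac{\ell x}K\Bigr)^{1/2}\Bigr)\\
&\ll U\LL\Bigl(\frac U{H_0^2}+\frac{x^{1/2}}{H_0^{3/2}}\Bigr)
\ll U\LL x^{-3\eps/2}. \qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{TypeII}
Let $\alpha_m$ and $\beta_n$ be complex numbers of modulus at most $1$. Then
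$$
\sum_{m,n\ge D/2}\alpha_m\beta_n\g(mn)\ll
U\LL^2\bigl(\kappa^{1/2}+x^{-\eps/4}\bigr).
$$
\end{lemma}

\begin{proof}
In a nonzero term, either $m\le2x^{1/2}$, or else $m>2x^{1/2}$ and
$n\le x^{1/2}$. By symmetry and a dyadic subdivision, it is enough to show
that
\be\label{Sbound}
S:=\sum_{K<m\le2K}\ \sum_n\alpha_m\beta_n\g(mn)\ll
U\bigl(\kappa^{1/2}\LL^{1/2}+x^{-\eps/4}\bigr)
\ee
for $D/4\le K\le2x^{1/2}$ and arbitrary coefficients of modulus at most
$1$. Put $A=UK/x$ and $B=U/K$. Then
\be\label{AB}
x^\del/4\le A\le4B,\qquad AB=U^2/x\le H_0x^{-\eps}.
\ee

Fix a smooth function $w:\RR\to[0,1]$ which is supported in $[1/2,3]$ and
equal to $1$ on $[1,2]$. By Cauchy's inequality,
$$
|S|^2\ll K\sum_{n,n'}\Bigl|\sum_mw(m/K)\g(mn)\g(mn')\Bigr| .
$$
Only $O(Bx/K)$ pairs $(n,n')$ contribute, since we must have $n\asymp x/K$
and $n-n'\ll B$. A second use of Cauchy's inequality gives
\be\label{SW}
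|S|^4\ll xUW,\qquad
W=\sum_{n,n'}\Bigl(\sum_mw(m/K)\g(mn)\g(mn')\Bigr)^2 .
\ee
Expanding the square, we have
\begin{multline*}
W=\sum_{h,r}\sum_{m,n}w\Bigl(\frac mK\Bigr)w\Bigl(\frac{m+h}K\Bigr)
\g(mn)\,\g(m(n+r))\\
\times\g((m+h)n)\,\g((m+h)(n+r)).
\end{multline*}
Define
$$
\Phi_{h,r}(a,t)=w(t/K)^2\,\g(a)\,\g(a+rt)\,\g(a+hx/t)\,\g(a+rt+hx/t).
$$
Both the summand in $W$ and $\Phi_{h,r}(mn,m)$ vanish unless $h\ll A$,
$r\ll B$, $K/2\le m\le3K$ and $|mn-x|\le2U$. There are $O(ABU)=O(U^3/x)$ such
quadruples. For each of them,
$$
hn-hx/m\ll AB,\qquad hr\ll AB,\qquad h/K\ll U/x .
$$
Hence, by \eqref{gamma} and \eqref{AB}, the summand equals
$\Phi_{h,r}(mn,m)+O(x^{-\eps})$. Also $r\ll B$ and $hx/t^2\ll B$, so
$\Phi_{h,r}$ satisfies the hypotheses of Lemma \ref{lattice} with
$Y=H_0/B$. It follows that
\be\label{WWh}
W=\sum_{h\ll A}W_h+O(U^3x^{-1-\eps}),\qquad
W_h=\sum_{r\in\ZZ}\iint\Phi_{h,r}(a,t)\,da\,\frac{dt}t .
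\ee
Trivially $W_0\ll BU=U^3/(xA)\ll U^3x^{-1-\eps}$.

Now let $h\ne0$. For real $v$, write $\g_v(a)=\g(a)\g(a+v)$. The function
$u\mapsto\int\g_v(a)\g_v(a+u)\,da$ has Fourier transform
$|\widehat{\g_v}|^2$. Poisson summation in $r$ therefore gives
$$
W_h=\sum_{j\in\ZZ}\int w(t/K)^2
\Bigl|\int\g(a)\g(a+hx/t)\,e(ja/t)\,da\Bigr|^2\frac{dt}{t^2}.
$$
For $j\ne0$ and any fixed $i$, integration by parts shows that the inner
integral is $\ll_iU(K/(|j|H_0))^i$. Hence the terms with
$|j|>J:=Kx^{-1/3}$ contribute $O(1/x)$. In the remaining terms we substitute
$v=hx/t$ and use $w\le1$, obtaining
$$
W_h\le\frac1{|h|x}\sum_{|j|\le J}\int
\Bigl|\int\g(a)\g(a+v)\,e\Bigl(\frac{jav}{hx}\Bigr)da\Bigr|^2dv+O(1/x).
$$

We apply Lemma \ref{quadratic} with $g(y)=\g(x+Uy)$, for which the number
$\kappa$ in \eqref{kappa} is admissible. By Plancherel's theorem,
$$
G(\tau)=\int\Bigl|\int g_\tau(y+s)\overline{g_\tau(y)}\,dy\Bigr|^2ds
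=\int\Bigl|\int g(y)g(y+s)e(2\tau ys)\,dy\Bigr|^2ds .
$$
Put $T=U^2/(2x)=AB/2$. The substitution $a=x+Uy$, $v=Us$ shows that the
integral over $v$ above equals $U^3G(Tj/h)$. We write $j/h=b/q$ in lowest
terms, with $q\ge1$. The sum of $1/|h|$ over the pairs $(h,j)$ giving a fixed
fraction $b/q$ is $O(\LL/q)$. So \eqref{WWh} yields
\be\label{Wfarey}
W\ll\frac{U^3}x\Biggl(x^{-\eps}+\LL\sum_{1\le q\ll A}\frac1q
\sum_{\substack{|b|\le J\\(b,q)=1}}G\Bigl(\frac{Tb}q\Bigr)\Biggr).
\ee

Let $Q=x^{1/20}$. Any two of the numbers $Tb/q$ in \eqref{Wfarey} differ by
$\gg T/A^2\gg1$, by \eqref{AB}. Hence, by \eqref{G1}, the terms with $q>Q$
contribute $O(\LL/Q)$ to the double sum. For fixed $q\le Q$, the numbers
$Tb/q$ are $(T/q)$-spaced and there are $O(J)$ of them. By \eqref{G2}, the
terms with $q\le Q$ contribute
$$
\ll\sum_{q\le Q}\frac1q\Bigl(\kappa^2+\Bigl(\frac{Jq}T\Bigr)^{1/2}\Bigr)
\ll\kappa^2\LL+\Bigl(\frac{JQ}T\Bigr)^{1/2}\ll\kappa^2\LL+x^{-1/25},
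$$
since $J\le2x^{1/6}$ and $T\ge\frac12x^{1/3-1/50}$. We conclude that
$$
W\ll\frac{U^3}x\bigl(\kappa^2\LL^2+x^{-\eps}\bigr),
$$
and \eqref{Sbound} follows from \eqref{SW}.
\end{proof}

\begin{lemma}\label{TypeI}
We have
$$
\sum_{d\le D}\Bigl|\sum_n\g(dn)\Bigr|\ll\kappa U\LL+Ux^{-1/10}.
$$
\end{lemma}

\begin{proof}
By Poisson summation, $\sum_n\g(dn)=d^{-1}\sum_\ell\widehat\g(\ell/d)$. The
terms with $\ell=0$ contribute $O(\kappa U\LL)$. In the other terms we write
$\ell/d=b/q$ in lowest terms and integrate by parts once. They contribute
$$
\ll\LL\sum_{q\le D}\sum_{\substack{b\ne0\\(b,q)=1}}
\frac{|\widehat{\g'}(b/q)|}{|b|}
\ll\LL D^{1/2}\Biggl(\sum_{q\le D}\sum_{(b,q)=1}
|\widehat{\g'}(b/q)|^2\Biggr)^{1/2}.
$$
The fractions $b/q$ are $D^{-2}$-spaced, $U\le D^2$, and
$\int|\g'|^2\ll U/H_0^2$. By \eqref{LS}, the last expression is
$$
\ll\LL D^{3/2}U^{1/2}H_0^{-1}\le U\LL x^{-1/6+7\del/2}\ll Ux^{-1/10}.
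\qedhere
$$
\end{proof}

\begin{lemma}\label{primes}
There is an absolute constant $C_1$ such that
$$
\Bigl|\sum_p\g(p)\Bigr|\le\frac{C_1\del U}{\LL}
+O\Bigl(U\LL^3\bigl(\kappa^{1/2}+x^{-\eps/4}\bigr)\Bigr).
$$
\end{lemma}

\begin{proof}
Put $z=x^{1/3-4\del}$, so that $Dz=x/D$. Since $D^3>2x$, an integer $\nu$ in
the support of $\g$ with $P^-(\nu)>D$ is a prime or a product of two primes.
Hence
$$
\sum_p\g(p)=S_1-S_2-\tfrac12S_3+O(Ux^{-1/2}),
$$
where the error accounts for squares of primes, and
$$
S_1=\sum_{P^-(\nu)\ge z}\g(\nu),\qquad
S_2=\sum_{z\le P^-(\nu)\le D}\g(\nu),\qquad
S_3=\sum_{p_1,p_2>D}\g(p_1p_2).
$$
Lemma \ref{TypeII} applies directly to $S_3$.

In $S_2$ write $\nu=pn$ with $z\le p\le D$ and $P^-(n)\ge z$. For each $p$,
the integer $n$ lies in an interval of length $4U/p\ge x^{1/4}$, and
$z\ge x^{1/4}$. The upper bound sieve \cite[Theorem 2.2]{HR} and Mertens'
estimate give, with absolute implied constants when $x$ is large,
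$$
S_2\ll\frac U\LL\sum_{z\le p\le D}\frac1p\ll\frac{\del U}\LL .
$$

Finally, $S_1=\sum_{d\mid\Pi(z)}\mu(d)\sum_n\g(dn)$. The terms with $d\le D$
are covered by Lemma \ref{TypeI}. If $d>D$, list the prime factors of $d$ in
decreasing order, and let $m$ be the shortest initial product which exceeds
$D$. Then $m$ lies in the set
$$
\mathcal M=\{m\mid\Pi(z):\ m>D\ge m/P^-(m)\},
$$
and $d=md'$ with $d'\mid\Pi(P^-(m))$. Conversely, each such pair $(m,d')$
arises from exactly one $d$. Summing over $d'$, we find that the terms with
$d>D$ total
\be\label{cross}
\sum_{m\in\mathcal M}\mu(m)\sum_{\substack{n\\P^-(n)\ge P^-(m)}}\g(mn).
\ee
Here $D<m<Dz$, so $n\ge D/2$ in every nonzero term. The indicator function of
the condition $P^-(n)\ge P^-(m)$ equals
$$
\int_0^1e\bigl(\theta P^-(n)\bigr)\,e\bigl(-\theta P^-(m)\bigr)
\sum_{0\le i\le x}e(-i\theta)\,d\theta,
$$
and the sum over $i$ has $L^1$ norm $O(\LL)$ on $[0,1]$. Applying Lemma
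\ref{TypeII} for each $\theta$ shows that \eqref{cross} is
$O(U\LL^3(\kappa^{1/2}+x^{-\eps/4}))$.
\end{proof}

%
\section{Proof of Theorem \ref{Theorem2}}
%

After decreasing $\eps$, we may assume that $\eps\le\del$ and
$H\ge x^{1/3+2\eps}$. We keep the notation \eqref{params}. Let $\Lambda$ be
the von Mangoldt function, and put
$$
R=\exp(\LL^{1/10}),\qquad
\Lambda^\sharp(n)=
\begin{cases}\prod_{p<R}(1-1/p)^{-1}&\text{if }(n,\Pi(R))=1,\\
0&\text{otherwise.}\end{cases}
$$
The following is the case of quadratic phases in
\cite[Theorem 1.1(ii)]{MSTT}.

\medskip

{\bf Theorem MSTT.} {\it Fix $\eta>0$ and $A>0$. If $x\ge3$ and
$x^{5/8+\eta}\le U\le x^{1-\eta}$, then
$$
\sum_{x<n\le x+U}\bigl(\Lambda(n)-\Lambda^\sharp(n)\bigr)e(P(n))
\ll_{A,\eta}\frac U{(\log x)^A},
$$
uniformly for all real polynomials $P$ of degree at most $2$.}

\medskip

We also need two standard sieve estimates. For $y\asymp x$ and
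$x^{1/3}\le L\le x$, the Brun--Titchmarsh inequality and the fundamental
lemma \cite[Theorem 2.5]{HR} give
\be\label{sieve}
\sum_{y<n\le y+L}\Lambda(n)\ll L,\qquad
\sum_{y<n\le y+L}\Lambda^\sharp(n)=L\bigl(1+O(1/\LL)\bigr),
\ee
with absolute implied constants.

Let $f(n)=\Lambda(n)-\Lambda^\sharp(n)$ for $x<n\le x+U$, and $f(n)=0$
otherwise. Define
$$
E(y)=\frac1H\sum_{y<n\le y+H}f(n),\qquad
\g_1(a)=\frac1H\int_{a-H}^aE(y)\,dy .
$$
Then
\be\label{dual}
\int E(y)^2\,dy=\sum_nf(n)\g_1(n).
\ee
By \eqref{sieve}, $|E|\le C_2$ for an absolute constant $C_2$. Thus
$|\g_1|\le C_2$, and $\g_1$ has Lipschitz constant $O(1/H)$.

Fix a smooth function $\varphi\ge0$, supported in $[-1,1]$, with
$\int\varphi=1$, and put
$$
\g(a)=\frac1{C_2}\int\g_1(a-H_0s)\varphi(s)\,ds .
$$
This function is supported in $[x-2H,x+U+2H]$ and satisfies \eqref{gamma}.
Moreover,
\be\label{approx}
\g_1=C_2\g+O(H_0/H)=C_2\g+O(x^{-\eps}).
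\ee
By construction, $C_2\g(a)=\sum_nf(n)\Psi(a-n)$ for a nonnegative, compactly
supported function $\Psi$ with $\int\Psi=1$. For any real polynomial $P$ of
degree at most $2$, Theorem MSTT therefore gives
$$
C_2\int\g(a)e(P(a))\,da=\int\Psi(s)\sum_nf(n)e(P(n+s))\,ds\ll U\LL^{-10}.
$$
The theorem applies because $2/3-\del\ge0.65>5/8$. In the notation
\eqref{kappa}, we have shown that
\be\label{kappasmall}
\kappa\ll\LL^{-10}.
\ee

By \eqref{sieve}, \eqref{dual} and \eqref{approx},
\be\label{Esplit}
\int E(y)^2\,dy=C_2\sum_n\Lambda(n)\g(n)-C_2\sum_n\Lambda^\sharp(n)\g(n)
+O(Ux^{-\eps}+H),
\ee
where the term $O(H)$ accounts for the integers $n$ outside $(x,x+U]$. On the
support of $\g$ we have $\log n=\LL+O(U/x)$, and higher powers of primes
contribute $O(Ux^{-1/2}\LL^2)$. Lemma \ref{primes} and \eqref{kappasmall} now
give
$$
\Bigl|\sum_n\Lambda(n)\g(n)\Bigr|\le C_1\del U+O(U/\LL).
$$
For the second sum in \eqref{Esplit}, divide the support of $\g$ into
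intervals of length $x^{1/3}$. On each of them $\g$ varies by
$O(x^{-\eps})$. By \eqref{sieve} and \eqref{kappasmall},
$$
\sum_n\Lambda^\sharp(n)\g(n)=\int\g(a)\,da+O(U/\LL)\ll U/\LL .
$$
Hence
$$
\int E(y)^2\,dy\le C_1C_2\del U+O(U/\LL).
$$

For $x\le y\le x+U-H$, the second estimate in \eqref{sieve} shows that
$$
\psi(y+H)-\psi(y)-H=HE(y)+O(H/\LL).
$$
By the first estimate in \eqref{sieve}, the range $x+U-H<y\le x+U$
contributes $O(H^3)$ to the integral in the theorem. That integral is
therefore at most $(C_1C_2\del+O(1/\LL))UH^2$. For large $x$, this proves
Theorem \ref{Theorem2} with $C=C_1C_2+1$. \qed

%
\section{Proof of Theorem \ref{Theorem1}}
%

Let $C$ be the constant in Theorem \ref{Theorem2}, and fix $\del=1/(144C)$.
Let $k$ be large and put $M=2^{k+1}-1$. Suppose that
\be\label{UH}
M^{2/3-\del/2}\le U\le M^{2/3-\del/4},\qquad H=\frac M{1000\,U}.
\ee
For $U\le t\le3U$, define
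$$
V(t)=\frac{Mt}{M-t},\qquad F(t)=\frac{tV(t)}{2M}=\frac{t^2}{2(M-t)}.
$$
In this range $V(t)=(1+o(1))t$ and $1\le V'(t)\le2$. We call $t\in[U,2U]$
\emph{good} if the fractional part of $F(t)$ lies in $[1/8,3/8]$.

\begin{lemma}\label{weird}
Suppose that $t$ is good, and that $p=2M-u$ and $q=2M+v$ are primes with
\be\label{uv}
t\le u<t+H,\qquad V(t)-H<v\le V(t).
\ee
Then $n=2^kpq$ is a primitive weird number.
\end{lemma}

\begin{proof}
We have $0<u,v\le3U$, and both $u$ and $v$ are odd. Since
$\sigma(n)=M(p+1)(q+1)$ and $2n=(M+1)pq$,
\be\label{Delta}
\Delta:=\sigma(n)-2n=M(p+q+1)-pq=M+M(u-v)+uv .
\ee
Equivalently, $\Delta=M+(M-u)(V(u)-v)$. By \eqref{uv},
$0\le V(u)-v\le3H$, and so
$$
0<\Delta\le4HM<pq .
$$
In particular, $\sigma(n)>2n$.

Suppose that $n$ is a sum of distinct proper divisors. The remaining proper
divisors then have sum $\Delta$. As $\Delta<pq$, each of them has the form
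$2^i$, $2^ip$ or $2^iq$ with $0\le i\le k$. Thus
$$
\Delta=c_0+c_1p+c_2q
$$
for some integers $0\le c_0,c_1,c_2\le M$. Since $p,q>M$, we have
$c_1+c_2\le4H$. Now $u-v$ is even, so reducing \eqref{Delta} modulo $2M$
gives
$$
M+uv\equiv c_0-c_1u+c_2v\pmod{2M}.
$$
Here $|c_2v-c_1u|\le12UH$, and $|uv-tV(t)|\le5UH$ by \eqref{uv}. Dividing by
$2M$, we find that $F(t)$ is congruent modulo $1$ to a number within
$17UH/(2M)<1/100$ of
$$
\frac12+\frac{c_0}{2M}\in\Bigl[\frac12,1\Bigr].
$$
This is impossible, because $t$ is good. Hence $n$ is weird.

Every proper divisor of $n$ divides one of $2^kp$, $2^kq$ and $2^{k-1}pq$.
The first two of these satisfy $\sigma(d)<2d$, because $p,q>M$. So does the
third, because $(2^k-1)(p+q+1)<3M^2<pq$. The inequality $\sigma(d)<2d$ is
inherited by divisors, so no proper divisor of $n$ is weird.
\end{proof}

We now count the pairs $(p,q)$ supplied by Lemma \ref{weird}. On $[U,2U]$ the
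function $F$ is increasing, $F'(t)\le(2+o(1))U/M$, and
$$
F(2U)-F(U)=\bigl(\tfrac32+o(1)\bigr)U^2/M\longrightarrow\infty .
$$
Each unit interval in the range of $F$ thus accounts for a set of good $t$ of
measure at least $(\frac18-o(1))M/U$. Altogether, the good $t$ have measure
at least $(\frac3{16}-o(1))U\ge U/6$.

The conditions \eqref{uv} say that $p\in(y_1,y_1+H]$ and $q\in(y_2,y_2+H]$,
where
$$
y_1=2M-t-H,\qquad y_2=2M+V(t)-H .
$$
As $t$ runs over $[U,2U]$, the number $y_1$ runs over an interval of length
$U$, and $y_2$ stays in an interval of length $2U$. Both intervals lie in
$[M,3M]$, and $|dy_i/dt|\ge1$. By \eqref{UH}, Theorem \ref{Theorem2} applies
to both intervals with $\eps=\del/5$. By Chebyshev's inequality, the set of
$t\in[U,2U]$ such that
$$
\psi(y_i+H)-\psi(y_i)<H/2\qquad\text{for }i=1\text{ or }i=2
$$
has measure at most $4C\del(U+2U)=U/12$.

There remains a set of good $t$ of measure at least $U/12$. For each $t$ in
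this set, both intervals $(y_i,y_i+H]$ contain $\gg H/\log M$ primes, since
higher prime powers contribute only $O(\log^2M)$ to
$\psi(y_i+H)-\psi(y_i)$. A given pair $(p,q)$ satisfies \eqref{uv} for a set
of $t$ of measure at most $H$. By Lemma \ref{weird}, we obtain
$$
\gg\frac UH\Bigl(\frac H{\log M}\Bigr)^2\gg\frac M{\log^2M}
$$
distinct pairs $(p,q)$ for which $2^kpq$ is a primitive weird number. All of
them satisfy $U\le2M-p\le3U$ and $2^{k+1}<p<q<2^{k+3}$.

Finally, let $U$ run over the powers of $4$ allowed by \eqref{UH}. There are
$\gg\log M$ of these, and they give disjoint ranges for $p$. The total number
of pairs is $\gg M/\log M\gg2^k/k$, and Theorem \ref{Theorem1} is proved.
\qed

\end{document}
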